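\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\cc}{\mathrm{CC}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\fid}{\mathrm{fid}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm i}
\newcommand{\inp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A quantum information approach to the log-rank conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a $\{0,1\}$-valued matrix of real rank $r$ and let $\cc(M)$ be its deterministic communication complexity. The log-rank conjecture predicts that $\cc(M)$ is polylogarithmic in $r$, while the best bound in the literature is $O(\sqrt r)$. We prove unconditionally that
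\[\cc(M)\le \exp\big(O((\log r)^{3/4}(\log\log r)^{1/4})\big).\]

The main step replaces a set of unit vectors by a low-degree polynomial map that approximately satisfies the same quadratic relations. This map is extracted from an approximate quantum cloning map. We deduce that a low-rank sign matrix has a large submatrix of small trace norm, and obtain a protocol by the method of Nisan and Wigderson.
\end{abstract}

\section{Introduction}

This paper applies quantum information theory to a classical question: how many bits must two parties exchange to evaluate an entry of a boolean matrix of real rank $r$? Ben-Sasson, Lovett and Zewi \cite{BLZ} showed that $O(r/\log r)$ bits suffice under the Polynomial Freiman--Ruzsa conjecture. We show, with no hypothesis, that $\exp((\log r)^{3/4+o(1)})$ bits suffice. This falls short of the log-rank conjecture, which we do not resolve.

\subsection{Rank and communication}

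Alice is given a row of a $\{0,1\}$-valued matrix $M$ and Bob is given a column. We write $\cc(M)$ for the worst-case number of bits they must exchange, deterministically, to learn the corresponding entry. Ranks are over $\R$ and logarithms are natural.

\begin{conjecture}[Log-rank, \cite{LS}]
If $M$ has rank $r$ then $\cc(M)\le(\log r)^{O(1)}$.
\end{conjecture}

The bound of \cite{BLZ} became unconditional with the theorem of Gowers, Green, Manners and Tao \cite{GGMT}. Before that, Lovett \cite{Lov} had proved $\cc(M)=O(\sqrt r\log r)$, and Rothvoss \cite{Rot} had given a short geometric proof. Sudakov and Tomon \cite{ST} improved this to $O(\sqrt r)$. On the other side, there are matrices with $\cc(M)=\Omega(\log^2 r)$, by work of Pabbaraju \cite{Pab} that sharpens \cite{GPW}. Our result is the following.

\begin{thm}[Main]\label{thm:main}
Every $\{0,1\}$-valued matrix $M$ of rank $r\ge3$ satisfies
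\[\cc(M)\le \exp\big(O((\log r)^{3/4}(\log\log r)^{1/4})\big).\]
\end{thm}

\subsection{Quadratic relations and the trace norm}

We write $\|\cdot\|_1$, $\|\cdot\|_2$, $\|\cdot\|_\op$ for the trace, Hilbert--Schmidt and operator norms. For finitely supported distributions $\mu,\nu$ on the unit sphere of $\R^r$, put $\Sigma_\mu=\E_{x\sim\mu}xx^\top$ and
\[\fid(\mu,\nu):=\|\Sigma_\mu^{1/2}\Sigma_\nu^{1/2}\|_1=\Big\|\big(\sqrt{\mu(x)\nu(y)}\,\inp{x,y}\big)_{x,y}\Big\|_1\le1 .\]
All entries of a sign matrix have the same square. When its trace norm is large, this forces the tensors $x\otimes x$ and $y\otimes y$ of a suitable factorization to lie near orthogonal subspaces. Our main lemma says that such a relation allows us to reduce the trace norm.

\begin{lem}[Main technical lemma]\label{lem:main}
For each $r\ge3$ there is $T=\exp(O((\log r)^{3/4}(\log\log r)^{1/4}))$ with the following property. Let $\mu,\nu$ be as above and let $P$ be an orthogonal projection on $\R^r\otimes\R^r$. Suppose that
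\[\|P(x\otimes x)\|\le1/T,\qquad \|(I-P)(y\otimes y)\|\le 1/T\]
on the supports of $\mu$ and $\nu$ respectively. Then there are distributions $\mu'\le e^T\mu$ and $\nu'\le e^T\nu$ with $\fid(\mu',\nu')\le1/8$.
\end{lem}

Balla, Hambardzumyan and Tomon \cite{BHT} found monochromatic submatrices by repeatedly decreasing a related norm, the $\gamma_2$ norm. A different link between the log-rank conjecture and quantum information appears in Barak, Kothari and Steurer \cite{BKS}.

\subsection{Proof overview}

\paragraph{From trace norm reduction to protocols.}
After $O(\log r)$ applications of Lemma~\ref{lem:main}, a sign matrix has normalized trace norm $O(T)$. Hyperplane rounding then gives a large monochromatic submatrix, and the reduction of Nisan and Wigderson \cite{NW} gives a protocol.

\paragraph{Reducing the trace norm.}
After reweighting $\mu$, we find a polynomial map $\beta$ of degree $O(D)$ whose components have Gram matrix close to $\Sigma_{\mu'}$, and for which $P(\beta\otimes\beta)$ almost vanishes. Let $\beta'$ be the corresponding map for $\nu$. Then the polynomial $\beta\cdot\beta'$ has an almost vanishing square. We show that the polynomial itself must then have small trace norm, which bounds $\fid(\mu',\nu')$.

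To find $\beta$, we encode $x\sim\mu$ as a coherent state with $k$ particles and add particles using a Petz recovery map. We choose $k$ where the entropy increments have stabilized, much as \cite{BLZ} choose a level at which iterated sumsets grow slowly. Adding a particle then changes the state by a polynomial of degree about $D=\log r/\log k$.

The key fact is that the Petz map almost commutes with multiplication by any scalar polynomial of low degree, even one that depends on $x$. Indeed, it hardly touches a subsystem of small entropy, and the interpolation trick of Beaver and Feigenbaum \cite{BF} writes the polynomial as a sum of functions of such subsystems. Measuring the resulting state gives approximate solutions of the quadratic relations that lie near a polynomial image of a Gaussian. A classical argument turns these into $\beta$.

The square inequality requires precision $\eps=D^{-O(D^2)}$, and interpolation requires $k=\eps^{-O(D)}$. Thus $D^4\log D$ is about $\log r$, which accounts for the exponent $3/4$.

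\paragraph{Paper organization.}
Section~\ref{sec:tech} proves Lemma~\ref{lem:main}. Section~\ref{sec:cc} deduces Theorem~\ref{thm:main} from it.

\section{Reducing the trace norm by means of a quadratic relation}\label{sec:tech}

The \emph{Fock space} $\F$ is the completion of $\C[\zeta]$, $\zeta\in\C^n$, in which monomials are orthogonal and $\|\zeta^\alpha\|^2=\alpha!$. Its norm is the $L^2$ norm under the standard complex Gaussian. We write $f_{\le d}$ for the part of $f$ of degree at most $d$, and identify homogeneous polynomials isometrically with symmetric tensors. The adjoint of multiplication is $f\mapsto f(\zeta^1+\zeta^2)$, so multiplication has norm at most $2^d$ on $\F_{\le d}\otimes\F_{\le d}$.

An element $\theta(\zeta,\zeta')$ of $\F\otimes\F$ is a matrix and has a trace norm. For vector-valued $u,u'$ we write $u\cdot u'=\sum_iu_i(\zeta)u'_i(\zeta')$, so that $\|u\cdot u'\|_1\le\|u\|\|u'\|$.

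Lemma~\ref{lem:main} follows from two statements. Here $\KL$ denotes relative entropy.

\begin{lem}[Polynomial solutions]\label{lem:poly}
Let $D$ and $1/\eps$ be integers with $D$ sufficiently large, $\eps\le D^{-D}$ and $r\le\eps^{-D^2}$. Suppose that $\|P(x\otimes x)\|\le\eps$ on the support of $\mu$. Then there are a distribution $\mu'$ with $\KL(\mu'\|\mu)\le\eps^{-O(D)}$, a vector $q\in\F\otimes\C^r$ whose components have Gram matrix $\Sigma_{\mu'}$, and a polynomial map $\beta:\C^n\to\C^r$ of degree at most $5D$, such that
\[\|\beta\|\le2,\qquad\|\beta_{\le D}-q\|\le10^{-2},\qquad\big\|\big(P(\beta(\zeta)\otimes\beta(\zeta))\big)_{\le5D}\big\|\le2^{O(D)}\sqrt\eps .\]
\end{lem}

\begin{lem}[Trace norm of a square]\label{lem:square}
If $d\ge2$ and $\theta(\zeta,\zeta')$ has degree at most $d$ in each of $\zeta,\zeta'$, then $\|\theta^2\|_1\ge d^{-O(d^2)}\|\theta\|_1^2$. Here $\theta^2$ is the square of $\theta$ as a polynomial.
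\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $D$ be the least sufficiently large integer with $D^4\log D\ge\log r$. Put $t=D^{-AD}$ and $\eps=t^{10D}$, where $A$ is a large integer constant. We take $T=\eps^{-O(D)}=\exp(O(D^3\log D))$, which has the required size.

Apply Lemma~\ref{lem:poly} to $(\mu,P)$ and to $(\nu,I-P)$, obtaining $\mu',q,\beta$ and $\nu',q',\beta'$. Suppose that $\fid(\mu',\nu')=\|q\cdot q'\|_1>1/16$. Then $\|\beta_{\le D}\cdot\beta'_{\le D}\|_1\ge1/25$. Put $u(\zeta)=\beta(t\zeta)$, $u'(\zeta')=\beta'(t\zeta')$ and $\theta=u\cdot u'$. Compressing $\theta$ to degree at most $D$ on both sides shows that $\|\theta\|_1\ge t^{2D}/25$. On the other hand
\[\theta^2=P(u\otimes u)\cdot(u'\otimes u')+(u\otimes u)\cdot(I-P)(u'\otimes u'),\]
and both projected factors have norm at most $2^{O(D)}(\sqrt\eps+t^{5D})$. Lemma~\ref{lem:square} gives $D^{-O(D^2)}t^{4D}\le2^{O(D)}t^{5D}$, which is false for large $A$.

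Thus $\fid(\mu',\nu')\le1/16$. The set where $\log(\mu'/\mu)\le2\KL(\mu'\|\mu)+2$ has $\mu'$-measure at least $1/2$. Condition $\mu'$ on it, and do the same for $\nu'$. This at most doubles $\fid$ and gives the required density bounds.
\end{proof}

\subsection{The trace norm of a square}

Lemma~\ref{lem:square} is a trace norm analogue of the product inequalities of Enflo and of Beauzamy, Bombieri, Enflo and Montgomery \cite{BBEM}. For the Fock norm, $\|f^2\|\ge\|f\|^2$ by Jensen's inequality. We reduce to this case by an optimal change of variables.

\begin{proof}[Proof of Lemma~\ref{lem:square}]
Let $\Lambda\ge d^2$ be a parameter, and let $\kappa$ stand for quantities of size $d^{O(d)}$ that do not depend on $\Lambda$. Pairings $\inp{f,V}$ with $f\in\C[\zeta]$ are taken in $\zeta$ only, so they are polynomials in $\zeta'$.

Let $\Gamma=\bigoplus_{m=1}^d\Gamma_m$, where $\Gamma_m\succeq0$ acts on homogeneous polynomials of degree $m$. Write $\Gamma=\sum_\alpha\phi_\alpha\phi_\alpha^*$ with each $\phi_\alpha$ homogeneous. Introduce variables $\xi_\alpha$ and let $\iota$ be the substitution $\xi_\alpha\mapsto\phi_\alpha$. For a sequence $\mathbf a$ of indices, let $\xi_{\mathbf a},\phi_{\mathbf a}$ be the corresponding products. Then
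\[\iota^*V=\sum_{\mathbf a}\frac{\xi_{\mathbf a}\inp{\phi_{\mathbf a},V}}{|\mathbf a|!},\qquad G:=\iota\iota^*=\sum_{\mathbf a}\frac{\phi_{\mathbf a}\phi_{\mathbf a}^*}{|\mathbf a|!}.\]
On $\F_{\le d}$, the operator $G$ is a polynomial of degree at most $d$ in $\Gamma$. Its derivative in direction $uu^*$ is $M_uGM_u^*$, where $M_u$ is multiplication by $u$. So the derivative is monotone in the direction, and in direction $\Gamma$ it is at most $dG$.

\paragraph{Choice of $\Gamma$.}
For a density matrix $\rho=\bigoplus_{m=1}^d\rho_m$, put $\bar\rho_m=\sum_{m'\ge m}\tr_{m'-m}\rho_{m'}$, where $\tr_j$ traces out $j$ tensor factors. Fix a full-rank $\rho^0$ and consider $\Gamma=\Lambda(\bar\rho+\bar\rho^0)$. Then $G$ is invertible on $\F_{\le d}$, and
\begin{equation}\label{eq:marg}
\tr\Gamma_m\le2\Lambda,\qquad\tr_j\Gamma_{m+j}\preceq\Gamma_m .
\end{equation}
Choose $\rho$ to minimize $\|G^{-1/2}\theta\|$, and scale $\theta$ so that the minimum is $1$. Put $V=G^{-1}\theta$ and $\tilde\theta=\iota^*V$. Then $\iota\tilde\theta=\theta$ and $\|\tilde\theta\|=1$. Moreover $\|\theta\|_1^2\le\tr(G|_{\F_{\le d}})\le\kappa\Lambda^d$.

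Let $u$ be a homogeneous unit vector of degree between $1$ and $d$. Moving $\rho$ toward $uu^*$ moves $\Gamma$ in a direction $\succeq\Lambda uu^*-\Gamma$. Minimality therefore gives
\begin{equation}\label{eq:opt}
\sum_{\mathbf a}\frac{\|\inp{u\phi_{\mathbf a},V}\|^2}{|\mathbf a|!}\le\frac d\Lambda .
\end{equation}
The term with $\mathbf a$ empty, together with $\|\inp{1,V}\|\le1$, gives $\|V\|_\op^2\le1+d^2/\Lambda\le2$. Hence $\|V^2\|_\op\le2\cdot4^d$.

\paragraph{Testing $\theta^2$ against $V^2$.}
We claim that $\|\iota^*(V^2)-\tilde\theta^2\|^2\le\kappa/\Lambda$. To compute $\inp{\phi_{\mathbf a},V^2}$, pair $\phi_{\mathbf a}(\zeta^1+\zeta^2)$ with $V\otimes V$ and multiply in $\zeta'$. Split each factor $\phi_\alpha(\zeta^1+\zeta^2)$ by bidegree. Only $\kappa$ patterns of bidegrees contribute. The patterns in which every factor depends on just one of $\zeta^1,\zeta^2$ sum to $\tilde\theta^2$.

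Fix any other pattern. Write each mixed factor, of bidegree $(m,j)$ with $m,j\ge1$, as $\sum_e\phi_{\alpha,e}(\zeta^1)e(\zeta^2)$, where $e$ ranges over an orthonormal basis in degree $j$. By \eqref{eq:marg},
\begin{equation}\label{eq:split}
\sum_{\alpha,e}\phi_{\alpha,e}\phi_{\alpha,e}^*=\binom{m+j}j\tr_j\Gamma_{m+j}\preceq2^{m+j}\Gamma_m .
\end{equation}
Let $\mathbf a,\mathbf b$ index the two kinds of pure factors and $\mathbf c$ the mixed ones. The contribution of the pattern has squared norm at most
\begin{align*}
\kappa\sum_{\mathbf a,\mathbf b,\mathbf c}\Big\|\sum_{\mathbf e}\Big\langle\phi_{\mathbf a}\prod_i\phi_{c_i,e_i},V\Big\rangle\otimes\Big\langle\phi_{\mathbf b}\prod_ie_i,V\Big\rangle\Big\|^2
&\le\frac\kappa\Lambda\sum_{\mathbf a,\mathbf c,\mathbf e}\Big\|\Big\langle\phi_{\mathbf a}\prod_i\phi_{c_i,e_i},V\Big\rangle\Big\|^2\\
&\le\frac\kappa\Lambda\|\tilde\theta\|^2 .
\end{align*}
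For the first inequality, \eqref{eq:opt} shows that the matrix whose column $\mathbf e$ is $(\inp{\phi_{\mathbf b}\prod_ie_i,V})_{\mathbf b}$ has squared operator norm at most $\kappa/\Lambda$. The second inequality is \eqref{eq:split}, applied to each mixed factor. This proves the claim.

Choose $\Lambda=d^{O(d)}$ so that $\|\iota^*(V^2)-\tilde\theta^2\|\le1/2$. Since $\|\tilde\theta^2\|\ge1$, the full inner product $\inp{V^2,\theta^2}=\inp{\iota^*(V^2),\tilde\theta^2}$ has modulus at least $1/2$. Hence $\|\theta^2\|_1\ge4^{-d-1}\ge d^{-O(d^2)}\|\theta\|_1^2$.
\end{proof}

\subsection{From random solutions to polynomial solutions}

For the rest of the section we assume the hypotheses of Lemma~\ref{lem:poly}. Let $C_0$ be a large constant. Call a quantity \emph{moderate} if it is at most $\eps^{-O(1)}$, and \emph{negligible} if it is at most $\eps^{\Omega(C_0)-O(1)}$, with implied constants independent of $C_0$. Negligible quantities remain so under square roots and multiplication by moderate ones. We finally fix $C_0$ so that all negligible quantities that occur are below $\eps^{30}$. Only the constant in the bound on $\KL(\mu'\|\mu)$ depends on $C_0$.

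\paragraph{Gaussian preliminaries.}
Let $\gamma$ be the standard real Gaussian measure. We use Wick products and the following inequalities, in which functions may take values in a Hilbert space \cite{Jan,Led}.
\begin{itemize}
\item Hypercontractivity: $\|Q\|_{L^p(\gamma)}\le(p-1)^{d/2}\|Q\|_{L^2(\gamma)}$ for $p\ge2$ and $\deg Q\le d$.
\item Log-Sobolev: $\KL(\|f\|^2\gamma\,\|\,\gamma)\le2\E_\gamma\|\nabla f\|^2$ when $\|f\|_{L^2(\gamma)}=1$.
\item Talagrand: any $g$ can be coupled with $\hat g\sim\gamma$ so that $\E\|g-\hat g\|^2\le2\KL(g\|\gamma)$.
\end{itemize}

Put $L=\eps^{-2}$ and $n=rL$. Split the variables into blocks $\zeta_1,\dots,\zeta_L\in\C^r$. A polynomial is \emph{multilinear} if it has degree at most one in each block. The \emph{influence} of a block is the squared norm of the part of the polynomial that involves it. For a multilinear map $p$ and $g=(g_1,\dots,g_L)\in\R^n$, write
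\[p_l:=p(\zeta_1,\dots,\zeta_l,g_{l+1},\dots,g_L)=p_l^0+p_l^1\zeta_l\qquad(0\le l\le L).\]
Here $p_l^1$ is a linear map from $\C^r$ to polynomial maps in the first $l-1$ blocks, and $p_0^1=0$. Given $\eta>0$, say that $g$ is \emph{good at $l$} if $\|p_l\|\le2$ and $\|p_l^1\|_\op\le\eta$. Say that $g$ is \emph{good} if it is good at every $l$.

\begin{proposition}[Random solutions]\label{prop:random}
There are $\mu',q$ as in Lemma~\ref{lem:poly}, a negligible $\eta$, a multilinear map $p$ of degree at most $D$, and jointly distributed $g\in\R^n$, $v\in\C^r$, such that:
\begin{enumerate}
\item[(a)] $\|p-q\|\le10^{-3}$, and every block has influence at most $D/L$ on $p$;
\item[(b)] $\|v\|\le2$ and $\E\|P(v\otimes v)\|^2=O(\eps)$;
\item[(c)] $\KL(g\|\gamma)$ is moderate, and $g$ is good with probability $1-O(\eps^{10})$;
\item[(d)] $\|v-p(g)1_{g\text{ good}}\|_{L^2}\le2\cdot10^{-3}$.
\end{enumerate}
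\end{proposition}

We first deduce Lemma~\ref{lem:poly} from the proposition. The following estimate provides an approximate product rule.

\begin{claim}\label{clm:third}
Let $\xi$ be a complex random vector with $\|\xi\|\le4$ and $\|\E\xi\xi^*\|_\op=\delta$, jointly distributed with $g\sim\gamma$. Then $\|\E[\xi\otimes\xi\otimes(1,g)]\|=O(\delta^{1/6})$.
\end{claim}

\begin{proof}
Cauchy--Schwarz gives $\|\E\,\xi\otimes\xi\|\le4\sqrt\delta$. It remains to bound $|\E\,\xi^\top B\xi|$ for $B=\sum_ig_iB_i$ with $\sum_i\|B_i\|_2^2=1$. Let $\Pi$ project onto the eigenspaces of $\sum_iB_i^*B_i$ with eigenvalue above $h=\delta^{2/3}$. Its rank is at most $1/h$, so $|\E\,\xi^\top B\Pi\xi|\le4\sqrt{\delta/h}$. For $B'=B(I-\Pi)$ we have
\[\E\|B'B'^*-\E B'B'^*\|_2^2\le2\sum_{i,j}\|B'_iB_j'^*\|_2^2=2\Big\|\sum_iB_i'^*B'_i\Big\|_2^2\le2h .\]
Hence $|\E\,\xi^\top B'\xi|^2\le16\,\E\,\xi^\top B'B'^*\bar\xi=O(\delta+\sqrt h)$.
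\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
We replace the blocks of $g$ by formal variables, one at a time. Multilinear maps in $l$ blocks form the space $\C^r\otimes\mathcal K^{\otimes l}$, where $\mathcal K=\C\oplus\C^r$. Starting from $\beta_0=v$, we construct random elements $\beta_l$ of this space with $\|\beta_l\|\le2$, and strings $y_l$ of at most $t=\eps^{-30}$ bits. For $l\ge1$, $\beta_l$ is a function of $\mathcal G_l=(g_{>l},y_{\le l})$.

\paragraph{The construction.}
We choose $y_l$ by the standard conditioning argument (cf.\ \cite{RT}). Condition on $(g_{>l},y_{<l})$ and view $\beta_{l-1}$ as a real vector. Repeatedly reveal a random sign of mean $\inp{u,\beta_{l-1}}/2$, where $u$ is a top unit eigenvector of the current conditional covariance. If the top eigenvalue is $\delta$, this lowers the expected total variance by at least $\delta^2/4$. So at some time within $t$ steps we have $\E\delta^2=O(1/t)$. Let $y_l$ consist of the signs revealed by that time. Then $\xi=\beta_{l-1}-\E[\beta_{l-1}|\mathcal G_l]$ satisfies
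\begin{equation}\label{eq:pin}
\E\,\|\E[\xi\xi^*|\mathcal G_l]\|_\op^2=O(1/t).
\end{equation}
The law of $g_l$ given $\mathcal G_l$ has expected relative entropy at most $\KL(g\|\gamma)+Lt$. By Talagrand's inequality there is a standard Gaussian $\hat g$, independent of $\mathcal G_l$, with $\|g_l-\hat g\|_{L^2}$ moderate. Define
\[\beta_l:=\E[\beta_{l-1}\otimes(1,\hat g)\mid\mathcal G_l].\]
By Bessel's inequality this operation contracts conditional $L^2$ norms. In particular $\|\beta_l\|\le2$.

\paragraph{Closeness to $p$.}
Let $\tilde p_l=p_l$ if $g$ is good at $l,\dots,L$, and $\tilde p_l=0$ otherwise. This is a function of $g_{>l}$. We have $\tilde p_0=p(g)1_{g\text{ good}}$ and $\tilde p_L=p$. The operation above sends $\tilde p_l^0+\tilde p_l^1\hat g$ to $\tilde p_l$.

If $g$ is good at $l-1$, then $\tilde p_{l-1}-\tilde p_l^0-\tilde p_l^1\hat g=\tilde p_l^1(g_l-\hat g)$, which has norm at most $\eta\|g_l-\hat g\|$. Otherwise the difference is $-(\tilde p_l^0+\tilde p_l^1\hat g)$, a vector of $L^4$ norm $O(1)$. By (c), the difference has $L^2$ norm $O(\eps^{5/2})$. Summing over $l$ and using (d),
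\[\|\beta_L-p\|_{L^2}\le2\cdot10^{-3}+O(\sqrt\eps).\]

\paragraph{The quadratic relation.}
The map $\mathsf m:(a,u)\otimes(a',u')\mapsto(aa',(au'+a'u)/\sqrt2)$ is a contraction $\mathcal K\otimes\mathcal K\to\mathcal K$. Put $P_l=P\otimes\mathsf m^{\otimes l}$. Expanding around $\E[\beta_{l-1}|\mathcal G_l]$ gives
\[P_l(\beta_l\otimes\beta_l)=\E\big[P_{l-1}(\beta_{l-1}\otimes\beta_{l-1}-\xi\otimes\xi)\otimes(1,\hat g/\sqrt2)\mid\mathcal G_l\big].\]
By Bessel's inequality, Claim~\ref{clm:third} and \eqref{eq:pin}, the $L^2$ norm of the left side grows by $O(t^{-1/12})=O(\eps^{5/2})$ at each step. By (b) it ends at $O(\sqrt\eps)$. Fix an outcome with $\|\beta_L-p\|\le5\cdot10^{-3}$ and $\|P_L(\beta_L\otimes\beta_L)\|=O(\sqrt\eps)$. The vector $P_L(\beta_L\otimes\beta_L)$ is the multilinear part of $P(\beta_L(\zeta)\otimes\beta_L(\zeta))$, with degree $m$ scaled by $2^{-m/2}$.

Truncate $\beta_L$ to degree $5D$, and then set to zero every block of influence above $\eps$. Call the result $\beta$. At most $20D/\eps$ blocks are removed, and their total influence on $p$ is $O(D^2\eps)$. Hence $\|\beta_{\le D}-q\|\le10^{-2}$. Up to degree $5D$, the multilinear part of $P(\beta(\zeta)\otimes\beta(\zeta))$ is a projection of the previous one, so it has norm at most $2^{O(D)}\sqrt\eps$. The remaining part comes from pairs of monomials that share a block. Its squared norm is at most $2^{O(D)}$ times the sum of the squared influences, and this sum is at most $20D\eps$.
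\end{proof}

\subsection{Approximate cloning}

\paragraph{Quantum preliminaries.}
See \cite{Hol} for background. We write $S$ for von Neumann entropy, and $I(B:C|R)=S(C|R)-S(C|BR)$ for conditional mutual information. The latter obeys the chain rule and lies between $0$ and $2\log\dim B$.

Fix $s\in[0,1]$ and put $z=1/2+\ii s$. For a state $\omega$ on $R\otimes C$, the \emph{Petz map} is the partial isometry
\[U_R:R\to R\otimes C\otimes C',\qquad U_R\chi=\sum_c\omega_{RC}^{z}(\omega_R^{-z}\chi\otimes c)\otimes c .\]
Here $C'$ is a copy of $C$, the sum is over a fixed real orthonormal basis, and powers are taken on supports. The first bound below is a known form of approximate recoverability; see \cite{JRSWW,FHSW,GW}. We include a proof.

\begin{lem}[Locality]\label{lem:petz}
Let $\omega_{BRC}$ be a finite-dimensional state that is separable between $BR$ and $C$. Put $\mathcal I=I(B:C|R)$ and $e(s)=\|(U_{BR}-I_B\otimes U_R)\omega_{BR}^{1/2}\|_2^2$. Then
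\[\int_0^1e(s)\,ds=O(\mathcal I),\qquad e(s)=O\big(\sqrt{\mathcal I(1+S(C))}\big)\quad\text{for every }s\in[0,1].\]
\end{lem}

\begin{proof}
Let $f(w)=\tr(\omega_{BRC}^{1-w}\omega_{RC}^w\omega_R^{-w}\omega_{BR}^w)$. Expanding the square gives $e(s)=2-2\operatorname{Re}f(z)$. We have $|f|\le1$ on $\operatorname{Re}w=0$, and by Cauchy--Schwarz also on $\operatorname{Re}w=1/2$. So $1-\operatorname{Re}f$ is a bounded nonnegative harmonic function on the strip between these lines. The Poisson formula gives $1-\operatorname{Re}f(t)\ge\Omega(t)\int_0^1e(s)\,ds$ for small $t>0$. As $f(0)=1$ and $f'(0)=-\mathcal I$, the first bound follows.

Choose unit eigenvectors $u,u'$ from eigenbases of $\omega_{RC}$ and $\omega_R\otimes I$, with eigenvalues $a,a'$, with probability $a|\inp{u,u'}|^2$. Put $Y=\log(a'/a)$. Then $\E Y=S(C|R)$. Separability gives $\omega_{RC}\preceq\omega_R\otimes I$, hence $\E e^{-Y}\le1$ and $\E|Y|\le S(C)+2$. Therefore
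\[\|(U_R(s)-U_R(s'))\omega_R^{1/2}\|_2^2=\E|e^{\ii(s-s')Y}-1|^2\le2|s-s'|(S(C)+2).\]
The same holds with $BR$ in place of $R$. Averaging over an interval of length $h\le1$ containing $s$ gives $e(s)=O(\mathcal I/h+h(1+S(C)))$. Since $\mathcal I\le S(C)$ by separability, we may optimize over $h$.
\end{proof}

\paragraph{Coherent states.}
Embed $\R^r$ in $\R^n$ by $x\mapsto(x,\dots,x)/\sqrt L$. For $k>0$ let $\Omega_x^k=\exp(\sqrt k\,x\cdot\zeta-k/2)\in\F$. With $a=\nabla$ the tuple of annihilation operators,
\[a\Omega_x^k=\sqrt k\,x\,\Omega_x^k,\qquad\inp{\Omega_x^k,\Omega_{x'}^k}=e^{k(\inp{x,x'}-1)}.\]
The substitution $\zeta\mapsto(\sqrt k\zeta^1+\sqrt u\zeta^2)/\sqrt{k+u}$ is an isometry $\F\to\F\otimes\F$. We use it to identify $\Omega_x^{k+u}$ with $\Omega_x^k\otimes\Omega_x^u$.

Given $x$ and $k$, put $c=a-\sqrt kx$. The map $f\mapsto f(c^*)\Omega_x^k$ is unitary. In this \emph{centered picture} we identify the state $f(c^*)\Omega_x^k$ with $f$. The \emph{degree} of a state always refers to this picture, in which the splitting isometry is given by the same substitution.

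For each angle $\varphi$, the components of $J_\varphi=e^{-\ii\varphi}c+e^{\ii\varphi}c^*$ commute. The map $Q\mapsto Q(J_\varphi)\Omega_x^k$ is unitary from $L^2(\gamma)$ onto $\F$. It sends the Wick monomial ${:}w^\alpha{:}$ to $e^{\ii\varphi|\alpha|}\zeta^\alpha$ in the centered picture. In particular the mean degree of $Q(J_\varphi)\Omega_x^k$ is $\E_\gamma\|\nabla Q\|^2$.

\paragraph{The choice of scale.}
Let $X$ be the support of $\mu$. Define $Z_k:\C^X\to\F$ by $e_x\mapsto\sqrt{\mu(x)}\,\Omega_x^k$. The matrix $K_k=Z_k^*Z_k$ is positive definite with trace $1$. Let $H(k)=S(K_k)$. A state on $n$ modes with one particle on average has entropy $O(\log n)$, so $H(1)=O(D^2\log(1/\eps))$.

For $b\in\{1,L,L+1\}$ let $\delta_b(k)=H(k)-H(k-b)$. This is a conditional entropy of a separable state. It lies in $[0,bH(1)]$, and it is nonincreasing in $k$ by strong subadditivity. Put
\[k_0=\eps^{-C_0D},\qquad\lambda=(1+3H(1))/\log k_0=O(D/C_0).\]
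Fix $k\ge k_0$ minimizing $\sum_b\delta_b(k)/b+\lambda\log k$. Then $k\le k_0^2$, any quantity $k^{-\Omega(1/D)}$ is negligible, and
\begin{equation}\label{eq:slope}
\delta_b(k)-\delta_b(k+u)\le b\lambda u/k\qquad(u>0).
\end{equation}

\paragraph{The cloned states.}
The operator $W_k=Z_kK_k^{z-1}$ is an isometry. For a Hilbert-valued function $F$ on $X$, let $M_Fe_x=e_x\otimes F(x)$ and define
\[\Xi_k(F)_x:=\mu(x)^{-1/2}\,W_kM_FK_k^{1-z}e_x,\qquad\mu_x(x'):=|K_k^{1-z}(x',x)|^2/\mu(x).\]
We use the same formulas for $W$ and $\Xi$ at other scales. The vector $\Xi_k(F)_x$ is linear in $F$, and its reduced state on the second factor is $\E_{x'\sim\mu_x}F(x')F(x')^*$. The distributions $\mu_x$ average to $\mu$. They arise by measuring pure states whose average is $K_k$, so Holevo's bound gives
\begin{equation}\label{eq:holevo}
\E_{x\sim\mu}\KL(\mu_x\|\mu)\le H(k)\le(k+1)H(1).
\end{equation}
Write $\Omega^b$ for the function $x\mapsto\Omega_x^b$, and put
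\[q_x=\Xi_k(\id)_x,\qquad\Psi_x=\Xi_k(\Omega^L)_x.\]
The components of $q_x$ have Gram matrix $\Sigma_{\mu_x}$. There is a linear map of norm $\sqrt e$ sending every $\Omega_{x'}^1$ to $x'$, and it sends $\Xi_k(\Omega^1)_x$ to $q_x$.

For random vectors we write $u\approx u'$ if $\E\|u-u'\|^2$ is negligible. Throughout, $x\sim\mu$.

Let $k'\ge k/2$. Substituting $\omega_R=Z_{k'}Z_{k'}^*$ and $\omega_{RC}=Z_{k'+b}Z_{k'+b}^*$ in the definition shows that the Petz map of the mixture of the vectors $\Omega_x^{k'}\otimes\Omega_x^b$ satisfies
\begin{equation}\label{eq:clone}
U_RW_{k'}=W_{k'+b}M_{\Omega^b}.
\end{equation}
The matrix $K_{k'}$ is a Poisson$(k')$ mixture of the density matrices $(\sqrt{\mu(x)\mu(x')}\inp{x,x'}^m)_{x,x'}$. Hence $\|K_{k'}-K_{k'+b}\|_1=O(b/\sqrt k)$. Recall that $\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1$ for $A,B\succeq0$, and that Lipschitz functions of Hermitian matrices are Lipschitz in $\|\cdot\|_2$. Applying this to $t\mapsto t^{1-2\ii s}$,
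\begin{equation}\label{eq:shift}
\|K_{k'}-K_{k'+b}\|_1\quad\text{and}\quad\|K_{k'}^{1-z}-K_{k'+b}^{1-z}\|_2\quad\text{are negligible.}
\end{equation}
In particular $U_R\Omega_x^{k'}\approx\Xi_{k'+b}(\Omega^b)_x$.

\begin{claim}\label{clm:degree}
For a suitable $s$, fixed from now on:
\begin{enumerate}
\item[(a)] $\Xi_{k+u}(\Omega^b)_x\approx\Xi_k(\Omega^b)_x\otimes\Omega_x^u$ whenever $u/k$ is negligible;
\item[(b)] $\E\|q_x-(q_x)_{\le D}\|^2\le10^{-8}$;
\item[(c)] $\E\|\Psi_x-(\Psi_x)_{\le N}\|^2\le\eps^{20}$ for some moderate $N$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $d_x$ be the distance between the two sides of (a), for arbitrary $u>0$. Apply Lemma~\ref{lem:petz} with $B,R,C$ holding $\Omega_x^u,\Omega_x^{k-b},\Omega_x^b$. By \eqref{eq:slope} we have $\mathcal I\le b\lambda u/k$. Also $\E d_x^2$ is $O(e(s))$ plus a negligible term. This proves (a) for every $s$.

A state of degree $m$, when split, leaves the second factor in $\Omega_x^u$ with probability $(1+u/k)^{-m}$. This is at most $1/2$ for $m\ge k/u$. So the part of $\Xi_{k+u}(\Omega^b)_x$ of degree above $k/u$ has norm at most $\sqrt2d_x$, and that of $\Xi_k(\Omega^b)_x$ has norm at most $3d_x$. For (b), take $b=1$ and $u=k/D$, and choose $s$ with $e(s)=O(\lambda/D)=O(1/C_0)$. For (c), take $b=L$ and $u=k/N$, and use the second bound of Lemma~\ref{lem:petz}.
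\end{proof}

\begin{lem}[Cloning commutes with polynomials]\label{lem:commute}
Let $b\in\{1,L\}$. Let $(x,\varphi,Q)$ be a finitely supported random triple, where $x\sim\mu$ and $Q$ is a real polynomial with $\deg Q\le4D$ and $\|Q\|_{L^2(\gamma)}\le1$. Put $V=e^{\ii Q(J_\varphi)}$. There are contractions $U_x$, which depend on the outcome only through $x$, such that
\[U_x\Omega_x^k\approx\Xi_k(\Omega^b)_x,\qquad U_xV\Omega_x^k\approx V\,\Xi_k(\Omega^b)_x .\]
If $b=L$, then also $U_xq_x\approx\Xi_k(\id\otimes\Omega^L)_x$. The error bounds do not depend on the law of the triple.
\end{lem}

\begin{proof}
\emph{Factoring $V$.} Add a second Fock space in the vacuum state $1$, with operators $a'$ and $J'_\varphi=e^{-\ii\varphi}a'+e^{\ii\varphi}a'^*$. Write $Q=\sum_m{:}Q_m{:}$ with $Q_m$ homogeneous, and put
\[Q^{[t]}=\sum_m{:}Q_m(J_\varphi+tJ'_\varphi){:}\,,\]
with Wick ordering for the joint Gaussian law. This is a polynomial in $t$ of degree less than $d:=4D+1$, and its Gaussian $L^2$ norm is at most $(1+t^2)^{2D}$. With $\tau=k^{1/(16D)}$, the vanishing of the $d$-th finite difference gives
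\[V\otimes I=V_d\cdots V_1,\qquad V_l=\exp\Big(\ii(-1)^{l+1}\tbinom dlQ^{[l\tau]}\Big).\]
Decompose $\F\otimes\F=B_l\otimes R_l$, where $B_l$ is the Fock space of the modes $(a+l\tau a')/\sqrt{1+l^2\tau^2}$. This decomposition does not depend on the triple, and $V_l$ acts only on $B_l$.

Let $\psi_l=V_l\cdots V_1(\Omega_x^k\otimes1)$. As a function of $(J_\varphi,J'_\varphi)$ it is $e^{\ii\Phi}$, where $\Phi$ has degree at most $4D$ and $\|\Phi\|_{L^2}^2\le D^{O(D)}\tau^{8D}$. Its mean degree is therefore $\E\|\nabla\Phi\|^2\le D^{O(D)}\sqrt k\le k/\tau^2$. The centering of $B_l$ is by a vector of squared length at most $k/\tau^2$. So in both $\psi_{l-1}$ and $\psi_l$, the mean number of particles in $B_l$ is $O(k/\tau^2)$. Truncate these two states to at most $k/\tau$ particles in $B_l$, and normalize. This changes them negligibly, and the truncated $B_l$ has dimension at most $(n+1)^{k/\tau}$.

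\emph{A map that avoids every $B_l$.} Append $m=\lceil k/\sqrt\tau\rceil$ systems $C_1,\dots,C_m$, each holding $\Omega_x^b$. For $1\le l\le d$, let $\omega_l$ be the resulting mixture over the triple and over the two truncated states. Let $\omega_0$ be the corresponding mixture for $\psi_0$. Let $\omega$ be the uniform mixture of $\omega_0,\dots,\omega_d$, with $l$ recorded in a further system $A$. All these states are supported on products of finite-dimensional spaces.

By the chain rule, there is $h<m$ with
\[I(A:C_{h+1}|\F\otimes\F,C_{\le h})_\omega+\sum_{l=1}^dI(B_l:C_{h+1}|R_l,C_{\le h})_{\omega_l}=O\Big(\frac{D\log n}{\sqrt\tau}\Big),\]
which is negligible. Let $U$ be the Petz map of $\omega$ that creates $C_{h+1}$ from $\F\otimes\F$ and $C_{\le h}$. Lemma~\ref{lem:petz} with $B=A$ shows that, on $\omega_l$, the map $U$ is negligibly close to the Petz map of $\omega_l$. For $l\ge1$, a second application with $B=B_l$ shows that it is negligibly close there to a contraction that acts trivially on $B_l$. That contraction commutes with $V_l$. Writing $F=\Omega_x^b$, we obtain
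\[U(\psi_l\otimes F^{\otimes h})\approx V_lU(\psi_{l-1}\otimes F^{\otimes h})\qquad(1\le l\le d).\]
For $l=0$, \eqref{eq:clone}, \eqref{eq:shift} and Claim~\ref{clm:degree}(a) give
\[U(\psi_0\otimes F^{\otimes h})\approx\Xi_k(\Omega^b)_x\otimes1\otimes F^{\otimes(h+1)}.\]
Define $U_x$ by appending $1\otimes F^{\otimes h}$, applying $U$, and taking the partial inner product with $1\otimes F^{\otimes(h+1)}$. The first two assertions follow.

\emph{The action on $q_x$.} Let $b=L$ and $k'=k+hL$. By Claim~\ref{clm:degree}(a), $\Xi_k(\Omega^1)_x\otimes F^{\otimes h}\approx\Xi_{k'}(\Omega^1)_x$. The average reduced state of the latter on its first factor is $W_{k'}K_{k'+1}W_{k'}^*$. By \eqref{eq:shift} this is negligibly close in trace norm to $W_{k'}K_{k'}W_{k'}^*$, the mixture of the $\Omega_x^{k'}$. So here too $U$ may be replaced by the Petz map of $\omega_0$. By \eqref{eq:clone}, \eqref{eq:shift} and Claim~\ref{clm:degree}(a), the image is
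\[\approx\Xi_{k'+L}(\Omega^{L+1})_x\approx\Xi_k(\Omega^1\otimes\Omega^L)_x\otimes F^{\otimes(h+1)}.\]
Now apply the bounded map $\Omega^1_{x'}\mapsto x'$.
\end{proof}

\subsection{Constructing the random solutions}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
Let $\sigma>0$ be a negligible number such that $\sigma^4$ bounds the mean squared errors in Lemma~\ref{lem:commute}.

In the centered picture, $q_x$ is a function of $\zeta_1+\dots+\zeta_L$. So in each homogeneous part, the squared norm is spread equally over all assignments of tensor indices to blocks. Let $p_x$ be the multilinear part of $(q_x)_{\le D}$. Then $\|p_x\|\le1$, $\|p_x-(q_x)_{\le D}\|^2\le D^2/L$, and every block has influence at most $D/L$.

\paragraph{Step 1: flattenings.}
By a \emph{flattening} of $p_x$ we mean the matrix obtained from one of its homogeneous tensors by taking a nonempty set of $\zeta$-indices as the column index and all other indices as the row index. We show that all flattenings have negligible operator norm, on average over $x$.

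Fix $1\le m\le D$, and for each $x$ a real homogeneous $\phi_x$ of degree $m$ and norm $1$. Let $\varphi$ be a uniformly random multiple of $2\pi/(2D+1)$, and put
\[Y=(\ii\sigma)^{-1}\,\E_\varphi\,e^{\ii m\varphi}\exp\big(\ii\sigma\,{:}\phi_x(J_\varphi){:}\big).\]
In the expansion of the exponential, the constant term averages to zero and the linear term contributes $\phi_x(c)$. By hypercontractivity, $Y-\phi_x(c)$ and its adjoint have norm at most $2^{O(D)}\sigma$ on states of degree at most $D$. Thus $Y\Omega_x^k\approx0$. Lemma~\ref{lem:commute} with $b=1$ gives $Y\Xi_k(\Omega^1)_x\approx0$, and so $Yq_x\approx0$. Testing against states of degree at most $D-m$ yields $\phi_x(c)(q_x)_{\le D}\approx0$.

Taking the worst $\phi_x$ for each $x$ proves the assertion for $(q_x)_{\le D}$, since complex test vectors cost only a factor $2$. To pass to $p_x$, we restrict the rows and columns and multiply entrywise by the indicator that their sets of blocks $S,S'$ are disjoint. This indicator equals $\sum_{E}(-1)^{|E|}1_{E\subseteq S}1_{E\subseteq S'}$, an inner product of vectors of lengths $2^{|S|/2}$ and $2^{|S'|/2}$. So the operator norm grows by at most $2^{D/2}$.

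\paragraph{Step 2: the good event.}
Let $Q_1,\dots,Q_{2r}$ be the real and imaginary parts of the components of $p_x$, as functions on $\R^n$. Put $n_i=\|Q_i\|_{L^2(\gamma)}$, so that $\sum_in_i^2\le1$. Define $h_x:\R^n\to\C^r$ by replacing each nonzero $Q_i$ with $(n_i/\sigma)\sin(\sigma Q_i/n_i)$. With $p=p_x$, consider the nonnegative polynomial
\[G_x(g)=\sigma^2\sum_{i:\,n_i>0}\frac{Q_i(g)^4}{n_i^2}+\sum_{l=1}^L\|p_l^1(p_l^1)^*\|_2^2+\sum_{l=0}^L\big(\|p_l\|^2-\|p\|^2\big)^2\]
of degree at most $4D$. If $G_x(g)\le\eta^4\le1$, then $g$ is good and $\|h_x(g)-p_x(g)\|\le\eta^2$.

We claim that $\E_x\E_\gamma G_x$ is negligible. For the first sum this is hypercontractivity. By the product formula for Wick polynomials, each Wick coefficient of $p_l^1(p_l^1)^*$ or of $\|p_l\|^2-\|p\|^2$ is a combination, of total weight $D^{O(D)}$, of contractions of a tensor of $p$ with a tensor of $\bar p$. In these contractions some indices are restricted to ranges of blocks. For $p_l^1(p_l^1)^*$, the contracted indices form a nonempty set of $\zeta$-indices. For $\|p_l\|^2-\|p\|^2$ the constant term vanishes, so the uncontracted indices of one of the two tensors form such a set. In both cases the contraction has norm at most $\|p\|$ times the operator norm of a flattening. Step 1 proves the claim.

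By hypercontractivity, $\E_x\|G_x\|_{L^2(\gamma)}\le\sigma_1^2$ for some negligible $\sigma_1>0$. Measure $J_0$ on the first factor of $\Psi_x$, and call the outcome $w$. Apply Lemma~\ref{lem:commute} with $b=L$, $\varphi=0$ and $Q=tG_x/\|G_x\|_{L^2(\gamma)}$ (or $Q=0$ if $G_x=0$), where $t$ is uniform in $[0,\sigma_1]$. A continuous $t$ is allowed by passing to the limit from finite grids. Since $V\Omega_x^k\approx\Omega_x^k$, we get $V\Psi_x\approx\Psi_x$. Also $\E_t|e^{\ii tu}-1|^2\ge1$ whenever $u\ge2/\sigma_1$. Hence $G_x(w)\le2\|G_x\|_{L^2(\gamma)}/\sigma_1$ except with negligible probability. By Markov's inequality there is a negligible $\eta$ such that
\begin{equation}\label{eq:good}
\Pr[G_x(w)>\eta^4]\quad\text{is negligible.}
\end{equation}

\paragraph{Step 3: fixing $x$.}
Apply Lemma~\ref{lem:commute} once more with $b=L$ and $\varphi=0$. This time let $Q=\pm\sigma Q_i/n_i$ with probability $n_i^2/2$ each, and $Q=0$ with the remaining probability. This gives $U_xh_x(J_0)\Omega_x^k\approx h_x(J_0)\Psi_x$. Also $h_x(J_0)\Omega_x^k\approx p_x$, because $p_x$ is multilinear. Since $U_x$ is a contraction, the last assertion of the lemma yields
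\begin{equation}\label{eq:close}
\|\Xi_k(\id\otimes\Omega^L)_x-h_x(J_0)\Psi_x\|\le\|q_x-p_x\|+\mathrm{err}_x,\qquad\E\,\mathrm{err}_x\text{ negligible.}
\end{equation}
Fix $x$ for which the four quantities averaged in \eqref{eq:holevo}, Claim~\ref{clm:degree}(b), (c) and \eqref{eq:good}, as well as $\mathrm{err}_x$, are at most ten times their means. Put $\mu'=\mu_x$ and drop the subscript $x$. Then (a) holds and $\KL(\mu'\|\mu)\le\eps^{-O(C_0D)}$.

\paragraph{Step 4: the vector $v$.}
We use a de Finetti argument in the style of \cite{BH}. The second factor of $\Psi$ lies in the span of the vectors $(\Omega^1_{x'})^{\otimes L}$. View it as a symmetric state of $L$ Fock spaces over $\R^r$, with annihilation operators $a^{(1)},\dots,a^{(L)}$. Then
\begin{equation}\label{eq:rel}
a^{(i)}\Psi=\Xi_k(\id\otimes\Omega^L),\qquad\|a^{(i)}\Psi\|=1,\qquad\|P(a^{(i)}\otimes a^{(j)})\Psi\|\le\eps .
\end{equation}
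The last bound is the hypothesis on $\mu$.

After measuring $w$, perform the heterodyne (coherent state) measurement on each of these spaces, with outcomes $o_1,\dots,o_L\in\C^r$. In any state, such an outcome has mean $\inp a$, and its second moment matrix has operator norm at most $1+\inp{a^*\cdot a}$.

Let $\E_i$ denote expectation given $w,o_1,\dots,o_i$. For $i<L$ put $u_i=\E_io_L=\E_io_{i+1}$. This martingale has $\E\|u_i\|^2\le1$. So some $i\le L-2$ has $\E\|u_{i+1}-u_i\|^2\le1/(L-1)$. For this $i$,
\[u_i\otimes u_i=\E_i[o_{i+1}\otimes o_L]-\E_i[o_{i+1}\otimes(u_{i+1}-u_i)].\]
The first term is the conditional expectation of $a^{(i+1)}\otimes a^{(L)}$. By \eqref{eq:rel}, its image under $P$ has expected norm at most $\eps$. By Cauchy--Schwarz and the second moment bound, the second term has expected norm at most $\sqrt{2/(L-1)}=O(\eps)$. Let $v$ be the radial projection of $u_i$ onto the ball of radius $2$. Then $\E\|P(v\otimes v)\|^2\le4\,\E\|P(u_i\otimes u_i)\|=O(\eps)$, which is (b).

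The vector $u_i-h(w)$ is the conditional expectation of $a^{(L)}-h(J_0)$. By \eqref{eq:close} and \eqref{eq:rel}, its $L^2$ norm is at most $10^{-3}$ plus a negligible term. When $G(w)\le\eta^4$, the point $p(w)$ lies in the ball of radius $2$ and within $\eta^2$ of $h(w)$. By \eqref{eq:good}, the same $L^2$ bound therefore holds for $v-p(w)1_{w\text{ good}}$.

Finally, let $g$ have the law of the outcome of measuring $J_0$ on the normalization of $\Psi_{\le N}$. The log-Sobolev inequality gives $\KL(g\|\gamma)\le2N$. By Claim~\ref{clm:degree}(c), we may couple $g$ with $(w,v)$ so that $\Pr[g\ne w]=O(\eps^{10})$. This proves (c) and (d).
\end{proof}

\section{From trace norm reduction to communication protocols}\label{sec:cc}

We now deduce Theorem~\ref{thm:main}. Let $A$ be a $\{\pm1\}$-valued matrix of rank at most $r$, and let $T$ be as in Lemma~\ref{lem:main}. For distributions $\mu,\nu$ on the rows and columns, let $\lambda(\mu,\nu)$ be the trace norm of $(\sqrt{\mu(x)\nu(y)}A_{xy})_{x,y}$. This matrix has Hilbert--Schmidt norm $1$, so $1\le\lambda(\mu,\nu)\le\sqrt r$. With $\lambda=\lambda(\mu,\nu)$, its singular value decomposition gives vectors $a_x,b_y\in\R^r$ such that, on the supports,
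\begin{equation}\label{eq:svd}
A_{xy}=\lambda\inp{a_x,b_y},\qquad\E\,a_xa_x^\top=\E\,b_yb_y^\top=\Sigma,\qquad\tr\Sigma=1,\qquad\|\Sigma\|_2=1/\lambda .
\end{equation}

\begin{lem}[Main technical lemma, matrix form]\label{lem:halve}
If $\lambda(\mu,\nu)\ge4T$, then there are $\mu'\le4e^T\mu$ and $\nu'\le4e^T\nu$ with $\lambda(\mu',\nu')\le\lambda(\mu,\nu)/2$.
\end{lem}

\begin{proof}
We always have $\lambda(\mu',\nu)\le\lambda\cdot(\E_{\mu'}\|a_x\|^2)^{1/2}$. So if $\|a_x\|\le1/2$ with probability at least $1/2$, it suffices to condition on this event. Otherwise condition $\mu$ on $1/2<\|a_x\|\le2$ and $\nu$ on $\|b_y\|\le2$. Both events have probability at least $1/4$.

Let $P$ project onto the span of the tensors $b_y\otimes b_y$. Since $\inp{a_x\otimes a_x,b_y\otimes b_y}=\lambda^{-2}$ for all $x,y$, the vector $P(a_x\otimes a_x)$ does not depend on $x$. It therefore equals $P\Sigma$, which has norm at most $1/\lambda$. Thus the laws of the unit vectors $a_x/\|a_x\|$ and $b_y/\|b_y\|$ satisfy the hypothesis of Lemma~\ref{lem:main}. Reweight the rows and columns by the densities it provides. Restoring the lengths of the vectors costs a factor of at most $4$, so the new trace norm is at most $4\lambda/8$.
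\end{proof}

The next proof ends with the rounding argument of Rothvoss \cite{Rot} and an observation of Gavinsky and Lovett \cite{GL}.

\begin{lem}[A large monochromatic submatrix]\label{lem:mono}
The matrix $A$ has a monochromatic submatrix containing an $e^{-O(T\log r)}$ fraction of its entries.
\end{lem}

\begin{proof}
Start with the uniform distributions and apply Lemma~\ref{lem:halve} $O(\log r)$ times. We reach $\mu,\nu$ with $\lambda\le4T$, whose densities are at most $e^{O(T\log r)}$. It suffices to find a monochromatic submatrix of measure $e^{-O(\lambda\log r)}$ under $\mu\times\nu$.

In \eqref{eq:svd}, condition on $\|a_x\|,\|b_y\|\le2$. After changing signs if necessary, the $+1$ entries have measure at least $1/2$. Keep the rows and columns whose vectors lie in each of $t$ independent random halfspaces through the origin. A $+1$ entry survives with probability at least $4^{-t}(1+1/(2\pi\lambda))^t$, and a $-1$ entry with probability at most $4^{-t}$. Let $m_\pm$ be the measures of the surviving entries of each sign. For a suitable $t=O(\lambda\log r)$ we have $\E[m_+-8rm_-]\ge4^{-t}$. So some submatrix of measure at least $4^{-t}$ has relative measure at most $1/(8r)$ of $-1$ entries.

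Inside it, keep the rows whose $-1$ entries have relative measure at most $1/(4r)$. These carry at least half of the row measure. Choose at most $r$ of them that span the rest, and delete every column in which a chosen row has a $-1$. At least $3/4$ of the column measure remains. Each kept row is now a multiple of the all-ones row, and it cannot be the all-$(-1)$ row. The remaining submatrix is monochromatic.
\end{proof}

\begin{thm}[Nisan--Wigderson \cite{NW}; see {\cite[Theorem 2.1]{LovS}}]\label{thm:NW}
Let $c$ be nondecreasing. Suppose that, for all $r$, every boolean matrix of rank at most $r$ has a monochromatic submatrix containing a $2^{-c(r)}$ fraction of its entries. Then every boolean matrix of rank $r$ has communication complexity $O(\log^2r+c(r)\log r)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing from $\{0,1\}$ entries to signs raises the rank by at most one. By Lemma~\ref{lem:mono}, Theorem~\ref{thm:NW} applies with $c(r)=\exp(O((\log r)^{3/4}(\log\log r)^{1/4}))$. The remaining powers of $\log r$ are absorbed in the implied constant.
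\end{proof}

\end{document}
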